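\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,times}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\EU}{\mathbb{E}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\unif}{\mathrm{unif}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\Del}{\mathsf{Del}}
\newcommand{\Mrg}{\mathsf{Mrg}}

\title{Shallow Quantum Supremacy Revisited: Provable Simulation of Sycamore-Class Circuits at Vanishing Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a classical sampling pipeline, with a proved error bound, for $n$-qubit random circuits on a square grid with Sycamore's coupler sequence and Haar-random two-qubit gates. At every fixed depth above an absolute constant, it runs in polynomial time and reproduces the output distribution to inverse-polynomial total variation error once the noise rate is a sufficiently large multiple of $(\log n)/n$. Only $O(\log n)$ readout errors per shot are needed. Earlier unconditional samplers at these depths required a noise rate independent of $n$, and the rate $(\log n)/n$ had been reached only under the unproved Scrooge hypothesis. We also show that, with no noise at all, all but $O(\log n)$ of the output bits can be sampled in polynomial time. Both results extend to growing depth in quasi-polynomial time. They are asymptotic and give no new timing for the 53-qubit experiment.
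\end{abstract}

\section{Introduction}
In 2019, Google sampled a 53-qubit, 20-cycle random circuit in minutes and put the classical cost at ten thousand years~\cite{arute}. Tensor network simulations have since reduced that cost to about 15 hours on 512 GPUs~\cite{pan} and then to 86.4 seconds on 1,432 GPUs~\cite{zhao}. Wold and Kasirajan~\cite{wold} report about 76 minutes with one GPU and 100 CPU jobs. They assess accuracy by a linear cross-entropy benchmarking (XEB) score of $0.549$ on a 14-cycle circuit.

Each of these records concerns one circuit size, and an XEB score does not bound the distance between two distributions. The records therefore leave open whether a device can escape classical simulation by adding qubits and lowering its error rate.

We address this question for shallow circuits. Like the pipeline of~\cite{wold}, ours divides the shots among independent jobs. It never constructs a global quantum state, and it draws each bit from a small window of the circuit. We prove that, at fixed and sufficiently large depth, this takes polynomial time and matches the whole output distribution of a device that makes $O(\log n)$ errors per shot.

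The reason is a property of the noiseless circuit. Once $O(\log n)$ suitably placed qubits are left unmeasured, distant output bits are nearly independent, whichever other bits we condition on.

\section{Background and Related Work}
Aharonov et al.~\cite{aharonov} gave a polynomial-time sampler at constant noise rate $\gamma$ for circuits that anticoncentrate, which requires depth $d=\Omega(\log n)$. For such depths on the grid, Go et al.~\cite{go} lowered the rate to order $\log n/(nd)$. At that scale, sampling to sufficiently high precision is hard under average-case conjectures for the noiseless circuit~\cite{gohard}. Nelson et al.~\cite{nelson} treat arbitrary local circuits beyond depth $\Theta(\gamma^{-1}\log\gamma^{-1})$. At fixed depth, this requires a fixed noise rate.

Sampling by local conditioning goes back to Napp et al.~\cite{napp} and was developed for noisy circuits in~\cite{lee,zhang}. Its correctness depends on the decay of conditional correlations. The closest earlier work is by Liu, McGinley, Schuster and Gosset~\cite{liu}. They conjecture that post-measurement states of shallow circuits follow a Scrooge ensemble. From this they deduce that tracing out a small region makes conditioning local, and that noise of order $(\log n)/n$ permits polynomial-time sampling. That picture is theirs. We prove both conclusions, for sufficiently large constant depth, without the conjecture. Table~\ref{tab:prior} compares the guarantees.

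\begin{table}[h]
\centering\small
\begin{tabular}{lllll}
\toprule
Work & Depth & Sufficient noise scale & Time & Hypothesis\\
\midrule
\cite{aharonov} & $\Omega(\log n)$ & constant & polynomial & anticoncentration\\
\cite{go} & $\ge c\log n$ & $\log n/(nd)$ & polynomial & none\\
\cite{nelson} & fixed, large & $(\log d)/d$ & polynomial & none\\
\cite{lee} & any & constant & quasi-polynomial & correlation decay\\
\cite{liu} & fixed, $>d^*$ & $(\log n)/n$ & polynomial & Scrooge\\
This work & fixed, $\ge d_0$ & $(\log n)/n$ & polynomial & none\\
This work & $d_0\le d\le\log^2 n$ & $d^7(\log n)/n$ & quasi-polynomial & none\\
\bottomrule
\end{tabular}
\caption{Samplers for two-dimensional circuits at inverse-polynomial error.}
\label{tab:prior}
\end{table}

Our proof uses several known tools. The identity/swap description of second moments is standard~\cite{dalzell}, and mixing estimates for the full grid that are sharper than our Lemma~\ref{lem:mix} are known~\cite{brick}. Two-replica expansions of covariances, combined with fractional moments, appear in disordered spin systems and coding theory~\cite{berretti,kudekar}. Conditional-independence determinants were used for noisy qubit chains in~\cite{pu}. Comparing a channel with an erasure channel in relative entropy follows~\cite{samorodnitsky,polyanskiy}. The new steps are an interface bound that needs no noise (Lemma~\ref{lem:interface}), its use in a square-root contour expansion (Proposition~\ref{prop:local}), and the passage from erased regions to scattered errors (Section~\ref{sec:fidelity}).

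\section{Methods}
\subsection{Circuit Definitions}
The $n=L^2$ qubits form an $L\times L$ grid and start in $|0^n\rangle$. Each of $d$ layers applies gates to a matching of grid edges, and every eight consecutive layers include every edge. This covers the repeated sequences \texttt{EFGH} and \texttt{ABCDCDAB} and the usual brickwork. The gates are drawn independently from two-qubit unitary 2-designs, such as the Haar measure. A last layer of independent single-qubit 2-design gates precedes the measurement. For Haar gates this layer does not change the ensemble.

We write $p$ for the noiseless distribution of the outcome $x\in\{\pm1\}^n$. In the noisy circuit, each qubit is depolarized with probability $\gamma$ just before measurement. Equivalently, its bit is \emph{erased} and replaced by a fair coin. Depolarizing noise at any known rates, including zero, may also act after each layer. We write $p_\gamma$ for the resulting distribution.

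The symbol $\EU$ averages over circuits and $\Ex$ over other randomness. Logarithms are natural, distances are in the $\ell_\infty$ norm, and arithmetic has unit cost. Throughout, $\alpha\ge1$ is fixed, $n$ is large in terms of $\alpha$, and $d_0\le d\le\log^2n$ for a large absolute constant $d_0$.

\subsection{Execution Pipeline}
Put $K=\lceil\log^4d\rceil$. Cut both axes, in the same way, into intervals of length between $4d$ and $8d$. Products of two intervals are \emph{blocks}. Group the intervals into runs of between $K$ and $2K$. Products of two runs are \emph{cells}. The cells form a $w\times w$ array, and each has at most $m=256K^2d^2$ qubits. Distances between cells are measured in this array, so diagonal neighbors are adjacent.

With the absolute constant $c_1$ of Proposition~\ref{prop:local}, set
\[
\lambda=e^{-c_1d},\qquad r=\Big\lceil\frac{(4\alpha+10)\log n}{c_1d}\Big\rceil,\qquad
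\theta=\frac1{128m^3},\qquad k=\Big\lceil\frac{80\alpha\log n}{\theta}\Big\rceil .
\]
Then $\lambda^{r/2}\le n^{-2\alpha-5}$, $r\le\alpha\log n$ and $\lambda\le1/81$. Fix $k$ vertical \emph{bands}, each $\lfloor w/2k\rfloor$ cells wide, separated by gaps of the same width. Since $k$, $r$ and $m$ are polylogarithmic in $n$, the gaps are at least $2r+2$ cells wide. Each band holds at least $n/(16k)$ qubits.

One shot is produced in four stages.
\begin{enumerate}[leftmargin=*]
\item \textbf{Noise Selection:} Draw the Pauli errors inside the circuit and absorb them into the gates, as in~\cite{liu}. From here on, $p$ refers to this modified circuit. Draw the set of erased bits. In each band $j$ that contains an erased bit, select the first cell $Q_j$, in a fixed order, that contains one.
\item \textbf{Bulk Sampling:} Draw the bits $y$ outside the selected cells one at a time. For each bit use its conditional probability under $p$, given only the earlier bits in cells within distance $r$ of its own.
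\item \textbf{Completion:} Let $y_j$ be the part of $y$ within distance $r$ of $Q_j$. Draw the bits $x_j$ of each $Q_j$ independently from
\[
\nu_j(\cdot\mid y_j)=(1-\lambda^r)\,p(\cdot\mid y_j)+\lambda^r\,\unif .
\]
\item \textbf{Post-Processing:} Replace every erased bit by a fair coin.
\end{enumerate}
A distribution conditioned on an event of probability zero is taken to be uniform.

\section{Analytical Setup}
Let $\pi=2^np$ be the density of $p$, and let $\|f\|_1$ be the mean of $|f|$ over uniform $x$. Let $A_X$ average over the bits in $X$. These operators are commuting projections, with $\|A_Xf\|_1\le\|f\|_1$ and $\|(1-A_X)f\|_1\le2\|f\|_1$. We call $A_X\pi$ a \emph{marginal}. For disjoint sets of cells $N,V$, define
\[
f[N,V]=\prod_{u\in N}(1-A_u)\prod_{v\in V}A_v\,f,\qquad f_S=f[S,S^c].
\]
Thus $f_S$ collects the Fourier terms of $f$ that involve exactly the cells of $S$, and $f[N,V]$ is the sum of $f_S$ over all $S\supseteq N$ disjoint from $V$.

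The \emph{cone} of $X$ is the set of gates joined to an output in $X$ by a forward path of wires. A gate of this cone on edge $e$ in layer $t$ has $\dist(e,X)\le d-t$. Cells at distance at least two have disjoint cones, so Fourier coefficients factor across them. For every marginal $f$,
\begin{equation}\label{eq:factor}
f_{S\cup S'}=f_S\,f_{S'}\qquad\text{if }\dist(S,S')\ge2 .
\end{equation}

\subsection{Second-Moment Dynamics}
Let $F_\sigma$ swap two copies of the qubits in $\sigma$. Averaging a single-qubit gate maps $Z\otimes Z$ to $(2F-1)/3$. Averaging a gate on $\{i,j\}$ fixes $1$ and $F_{\{i,j\}}$ and maps $F_{\{i\}}$ to $\frac25(1+F_{\{i,j\}})$. Since $1+(2F-1)/3=\frac23+\frac13\cdot2F$, any circuit $U$ of independent 2-design gates that ends with single-qubit gates on $X$ satisfies
\begin{equation}\label{eq:chain}
\sum_{I\subseteq X}\EU\,(U^\dagger Z_IU)^{\otimes2}=\Ex\big[2^{|H|}F_H\big].
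\end{equation}
Here $H$ is the final state of the following Markov chain. Initially, each qubit of $X$ belongs to $H$ independently with probability $1/3$. The two-qubit gates are then processed from last to first. Each replaces the two membership bits of its qubits by their OR with probability $1/5$, and by their AND otherwise.

A \emph{wall} is an edge with exactly one endpoint in $H$. A gate on a wall changes one site, which we call a \emph{flip}. A \emph{round} is eight layers. We use four facts.
\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item If two chains use the same OR/AND choices, inclusion between them is preserved.
\item The quantity $2^{|H|}(5/4)^{\#\text{flips}}$ is a martingale, because $\frac15\cdot2+\frac45\cdot\frac12=\frac45$.
\item If a round starts with $j$ walls on edges that receive a gate in that round, it has at least $j/4$ flips. Indeed, an endpoint of each such wall flips no later than that gate.
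\item At all times, $2^{|\sigma|}\Pr[H=\sigma]\le1$ for every set $\sigma$.
\end{enumerate}
For (P4), it suffices to show $g(\sigma):=\Ex\,4^{|H\cap\sigma|}\le2^{|\sigma|}$. This holds initially. A gate with both or neither of its qubits in $\sigma$ leaves $g(\sigma)$ unchanged. A gate on $\{i,j\}$ with $i\in\sigma$ and $j\notin\sigma$ replaces it by $\frac15g(\sigma\cup\{j\})+\frac45g(\sigma\setminus\{i\})$, which is at most $(\frac25+\frac25)2^{|\sigma|}$ by induction.

\begin{lemma}\label{lem:mix}
Run the chain on a rectangle with at most $s$ sites. Suppose that, apart from $\kappa$ exceptional edges, every edge receives a gate in each of the first $t_0=\lceil40\log^2(2s+1)\rceil$ rounds. After these rounds, $\Ex\,2^{|H|}\le2^{\kappa+1}(2s+1)^{29}$.
\end{lemma}
\begin{proof}
Put $\Lambda=\log(2s+1)$ and count walls only on nonexceptional edges. These edges form a graph with at most $\kappa+1$ components. A set is determined by its walls and one bit per component, so at most $2^{\kappa+1}e^{j\Lambda}$ sets have at most $j$ walls. Let $z_t$ be the value of $2^{-\kappa-1}\Ex\,2^{|H|}$ after $t$ rounds. Apply (P4) and (P2) to the sets with at most $j$ walls, and (P3) and (P2) to the rest. Since $(4/5)^{1/4}\le e^{-1/20}$,
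\[
z_{t+1}\le e^{j\Lambda}+e^{-(j+1)/20}z_t .
\]
Put $\ell_t=\max(0,\log z_t)$ and choose $j=\lfloor\ell_t/2\Lambda\rfloor$. This gives $\ell_{t+1}\le(1-\frac1{40\Lambda})\ell_t+\log2$. As $\ell_0\le s$, we get $\ell_{t_0}\le se^{-\Lambda}+40\Lambda\log2\le29\Lambda$.
\end{proof}

\subsection{Interface Bound}
A second-moment bound for the whole shallow circuit would lose a factor exponential in $n$. The next lemma avoids this by averaging only the gates near the cells of interest.

\begin{lemma}\label{lem:interface}
There is an absolute constant $c_0>0$ such that, with $\eta=e^{-c_0d}$, the following holds. If $N,V$ are disjoint and every cell of $N$ is adjacent to a cell of $V$, then $\EU\|f[N,V]\|_1\le\eta^{|N|}$ for every marginal $f$.
\end{lemma}
\begin{proof}
It suffices to treat $f=\pi$. Choose $N'\subseteq N$ with $|N'|\ge|N|/169$ and mutual distances at least $7$. For each $u\in N'$ choose a neighbor $v(u)\in V$. We keep the factors $(1-A_u)A_{v(u)}$ and drop all others, at a cost of at most $2^{|N|}$.

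\emph{Step 1: choosing patches.} For $u\in N'$, let $R_0$ be the $3\times3$ array of cells around $u$. Let $R_\rho$ be $R_0$ enlarged by $\rho$ blocks in each direction. All regions are clipped to the grid. The rectangle $R_K$ has at most $64K^2$ blocks. For each such block $\beta$, insert $1=A_\beta+(1-A_\beta)$ and expand. This gives at most $2^{64K^2}$ terms per cell $u$. Fix one term, and call $\beta$ \emph{active} if it carries $1-A_\beta$. In a nonzero term, some block of $u$ is active and no block of $v(u)$ is.

Let $n_\rho$ count the active blocks of $R_\rho$. Since $n_0\ge1$ and $n_K\le64K^2$, some $\rho=\rho(u)<K$ satisfies
\begin{equation}\label{eq:ring}
n_{\rho+1}-n_\rho\le\frac{10\log K}{K}\,n_\rho .
\end{equation}
Call the active blocks of $R_\rho$ \emph{inner}. Let $X_u$ be the union of the active blocks of $R_{\rho+1}$, and put $X=\bigcup_uX_u$. Let $Y$ consist of the qubits outside all the rectangles $R_{\rho+1}$. Drop the factors of blocks in $Y$ and of active blocks that are not inner. This costs at most $2^{64K^2}$ per cell $u$. By Cauchy--Schwarz and Parseval, the norm of what remains is at most
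\begin{equation}\label{eq:parseval}
\sum_{x_Y}p(x_Y)\Big(\sum_I\Ex_p\big[\textstyle\prod_{i\in I}x_i\bigm|x_Y\big]^2\Big)^{1/2},
\end{equation}
where $I$ ranges over the subsets of $X$ that meet every inner block.

\emph{Step 2: conditioning on the exterior.} Define
\[
h(e)=d-\max\{\dist(e,X),\dist(e,Y)\}.
\]
Call the gate on edge $e$ in layer $t$ \emph{early} if $t\le h(e)$. All other gates, including the single-qubit ones, are \emph{late}. The values of $h$ on edges sharing a qubit differ by at most one. Hence every predecessor of an early gate is early, and we may apply all early gates first.

Every gate in the cones of both $X$ and $Y$ is early. Consequently, $X$ together with the late gates in its cone occupies different qubits from $Y$ together with the late gates in its cone. Condition on the early gates, the cone of $Y$, and the outcome $x_Y$. This leaves a normalized state $\varrho$ on the first group of qubits, and $\varrho$ does not depend on the late gates in the cone of $X$.

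Let $B_u$ be $R_{\rho+1}$ enlarged by $d$ sites. These rectangles are disjoint, and $B_u$ contains the cone of $X_u$. Let $U_u$ be the circuit of all late gates in $B_u$, and put
\[
\Omega_u=\sum_I\EU\,(U_u^\dagger Z_IU_u)^{\otimes2},
\]
summed over the subsets of $X_u$ that meet every inner block in $R_\rho$. Gates outside the cone of $X_u$ cancel in this expression. After extending $\varrho$ arbitrarily to the unused qubits, the conditional mean of the sum over $I$ in~\eqref{eq:parseval} is $\mathrm{tr}[\varrho^{\otimes2}\bigotimes_u\Omega_u]$. By Jensen's inequality, the mean of~\eqref{eq:parseval} is at most $\prod_u\|\Omega_u\|^{1/2}$, in the operator norm.

\emph{Step 3: cancellation.} Fix $u$. For a set $J$ of inner blocks, let $H^J$ be the chain for $U_u$ with the initial sites in the other inner blocks removed. Couple all these chains by the same initial bits and OR/AND choices. Let $H$ be the chain in which nothing is removed. Inclusion--exclusion and~\eqref{eq:chain} give
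\[
\Omega_u=\Ex\sum_J(-1)^{n_\rho-|J|}\,2^{|H^J|}F_{H^J}.
\]
Let $\beta^+$ be the set of sites within distance $d$ of $\beta$. The chains $H^J$ and $H^{J\cup\{\beta\}}$ can differ only inside $\beta^+$, and both are contained in $H$ by (P1). If $H$ ever misses $\beta^+$, they agree from then on, for every $J$, and the alternating sum vanishes. Therefore
\begin{equation}\label{eq:survive}
\|\Omega_u\|\le2^{n_\rho}\,\Ex\big[2^{|H|}\one_{\mathcal E}\big],
\end{equation}
where $\mathcal E$ is the event that $H$ meets $\beta^+$ at all times, for every inner block $\beta$.

\emph{Step 4: the first rounds.} Apply Lemma~\ref{lem:mix} on $B_u$, with $s=O(K^2d^2)$ and $t_0=O(\log^2d)$. An edge is exceptional only if $h(e)>d-8t_0$, that is, if it is within distance $8t_0$ of both $X$ and $Y$. Such an edge lies within $O(t_0)$ of the perimeter of an active block of $R_{\rho+1}\setminus R_\rho$. By~\eqref{eq:ring},
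\[
\kappa=O(t_0d)\,(n_{\rho+1}-n_\rho)=o(d)\,n_\rho\qquad(d\to\infty).
\]
After $t_0$ rounds we thus have $\Ex\,2^{|H|}\le e^{o(d)n_\rho}$.

\emph{Step 5: the remaining rounds.} All gates within distance $d$ of $R_\rho$ are late, because they are at distance at least $3d$ from $Y$. We claim that on $\mathcal E$ this region always contains at least $n_\rho/4$ walls.

If no inner block $\beta$ has $\beta^+\subseteq H$, then each of the $n_\rho$ rectangles $\beta^+$ contains a wall. An edge lies in at most four of them, which gives the claim. Otherwise, some inner block $\beta$ is contained in $H$. A block of $v(u)$ is disjoint from $X$ and has sides at least $4d$, so it contains a $2d\times2d$ square that $H$ never reaches. Pair $2d$ rows through this square with $2d$ columns through $\beta$. Following each row and then its column gives $2d$ edge-disjoint paths in $R_\rho$ from the square to $\beta$. Each contains a wall, and $2d\ge16K^2\ge n_\rho/4$. This proves the claim.

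By (P3), on $\mathcal E$ each of the remaining $\lfloor d/8\rfloor-t_0$ rounds has at least $n_\rho/16$ flips. Combining (P2), Step 4 and~\eqref{eq:survive},
\[
\|\Omega_u\|\le e^{o(d)n_\rho}(4/5)^{n_\rho(\lfloor d/8\rfloor-t_0)/16}\le e^{-d/1000}.
\]
Restoring all dropped factors gives $\EU\|\pi[N,V]\|_1\le2^{|N|}\big(2^{128K^2}e^{-d/2000}\big)^{|N'|}$. Since $K^2=o(d)$, the lemma follows.
\end{proof}

\subsection{Contour Expansion}
For a set of cells $T$, let $\partial T$ be the cells of $T$ that have a neighbor outside $T$. Fix a set $\mathcal M$ of \emph{marked} cells. A connected set $\Gamma$ is \emph{anchored} if it is within distance $|\Gamma|$ of $\mathcal M$. Let $\core(W)$ be the union of the anchored components of $W$. It contains every anchored connected subset of $W$. For an integer $j\ge1$, define $\phi_j(T)=\one[\,|\core(\partial T)|\ge j\,]$.

\begin{lemma}\label{lem:expand}
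There is a finite expansion
\[
\phi_j(T)=\sum_\iota\pm\one[N_\iota\subseteq T,\ V_\iota\cap T=\emptyset]
\]
in which each pair $(N_\iota,V_\iota)$ satisfies the hypothesis of Lemma~\ref{lem:interface}, and
$\sum_\iota\xi^{|N_\iota|}\le e^{|\mathcal M|}\xi^{j/2}$ for all $0<\xi\le2^{-40}$.
\end{lemma}
\begin{proof}
M\"obius inversion gives $\phi_j(T)=\sum_W\mu(W)\one[W\subseteq\partial T]$, with integer coefficients
\[
\mu(W)=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}\,\one[\,|\core(W')|\ge j\,].
\]
Clearly $|\mu(W)|\le2^{|W|}$, and $\mu(W)=0$ if $|W|<j$. Also $\mu(W)=0$ if $W$ has a component that is not anchored, since toggling a cell of that component never changes $\core(W')$. Next,
\[
\one[W\subseteq\partial T]=\prod_{u\in W}\one[u\in T]\Big(1-\prod_{v\sim u}\big(1-\one[v\notin T]\big)\Big).
\]
Expanding, and discarding zero terms, gives at most $2^{8|W|}$ terms of the required form with $N_\iota=W$.

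By depth-first traversal, at most $64^i$ connected sets of size $i$ contain a given cell. So there are at most $|\mathcal M|(2i+1)^264^i\le|\mathcal M|\,576^i$ anchored sets of size $i$. Summing over those $W$ whose components are all anchored,
\[
\sum_\iota\xi^{|N_\iota|}\le\xi^{j/2}\sum_W\big(2^9\sqrt\xi\big)^{|W|}
\le\xi^{j/2}\exp\Big(|\mathcal M|\sum_{i\ge1}(576/2^{11})^i\Big)\le e^{|\mathcal M|}\xi^{j/2}.\qedhere
\]
\end{proof}

We also need a standard planar fact. The parity proof is Tim\'ar's~\cite{timar}.

\begin{lemma}\label{lem:planar}
Let $\mathcal K$ be a component of $T$, and let $O$ be a component of the complement of $\mathcal K$. The set $\Gamma$ of cells outside $O$ that are adjacent to $O$ is a connected subset of $\partial T$. Either $|\Gamma|\ge w$, or the smallest rectangle containing $\Gamma$ contains $O$ or $O^c$.
\end{lemma}
\begin{proof}
The cells of $\Gamma$ lie in $\mathcal K$, and their neighbors in $O$ lie outside $T$. Hence $\Gamma\subseteq\partial T$. Both $O$ and $O^c$ are connected. Suppose $\Gamma$ splits into two mutually nonadjacent parts, and consider the edges from the first part to $O$. Every triangle of cells contains an even number of these edges. Triangles generate the cycle space, so every cycle does too. But some cycle crosses between $O$ and $O^c$ exactly once at each part, a contradiction.

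If $|\Gamma|<w$, the rectangle has both sides shorter than $w$, so its complement is connected. That complement avoids $\Gamma$, and therefore lies wholly in $O$ or wholly in $O^c$.
\end{proof}

\subsection{Erasing a Single Bit}
The last tool compares deleting one random bit of a cell with discarding almost all information about the cell. Write $D$ for relative entropy, and let $\Del_a$ delete bit $a$. Given a set $G$ of strings, let $\Mrg$ send every string in $G$ to one common symbol and leave the other strings unchanged.

\begin{lemma}\label{lem:bit}
Let $\nu$ be a positive distribution on $\{\pm1\}^b$, where $1\le b\le m$, and put $\tau=\TV(\nu,\unif)$. There is a set $G$, depending only on $\nu$, such that $\unif(G^c)\le32m\tau$ and every distribution $\mu$ satisfies
\[
\frac1b\sum_{a=1}^bD(\Del_a\mu\,\|\,\Del_a\nu)\le(1-\theta)\,D(\mu\|\nu)+\theta\,D(\Mrg\,\mu\,\|\,\Mrg\,\nu).
\]
\end{lemma}
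\begin{proof}
We use canonical paths~\cite{diaconis}. Let $G_0=\{x:\frac12\le2^b\nu(x)\le2\}$, so that $\unif(G_0^c)\le4\tau$. Call $(x,z)$ \emph{clear} if the path from $x$ to $z$ that updates coordinates in order stays in $G_0$. For uniform $x,z$, each of its $b+1$ points is uniform. Let $G\subseteq G_0$ consist of those $x$ for which at least three quarters of all $z$ give a clear pair. Markov's inequality gives $\unif(G^c)\le16(b+1)\tau\le32m\tau$. If $G$ is empty, the claim is the data processing inequality.

Otherwise, put $g=\sqrt{\mu/\nu}$ and let $\mathcal D=2^{-b}\sum(g(x)-g(x'))^2$, summed over the cube edges inside $G_0$. For uniform $z$, put $s(x)=\Ex_z[(g(x)-g(z))^2\one_{\rm clear}]$. Cauchy--Schwarz along the path shows that the uniform mean of $s$ is at most $b\mathcal D$. Any $x,x'\in G$ are both clear with at least half of all $z$, so $(g(x)-g(x'))^2\le4s(x)+4s(x')$. With $\nu_G=\nu(\cdot\mid G)$, it follows that
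\[
\nu(G)\Var_{\nu_G}(g)\le4\sum_{x\in G}\nu(x)s(x)\le8b\mathcal D .
\]
Write $\Ent(f)=\Ex f\log f-\Ex f\log\Ex f$. Rothaus's lemma~\cite{rothaus} states that $\Ent(g^2)\le\Ent((g-\Ex g)^2)+2\Var(g)$. Every atom of $\nu_G$ is at least $2^{-b-1}$, so $\Ent_{\nu_G}(g^2)\le(2+\log2^{b+1})\Var_{\nu_G}(g)\le4b\Var_{\nu_G}(g)$. Merging therefore lowers $D(\mu\|\nu)$ by
\[
\nu(G)\Ent_{\nu_G}(g^2)\le32b^2\mathcal D .
\]
For $g\ge0$ we also have $\Ent(g^2)\ge\Var(g)$, which follows from $\log t\ge1-1/t$ after normalizing $\Ex g^2=1$. Applied to each cube edge $\{x,x'\}$ in direction $a$, this shows that $\Del_a$ lowers the relative entropy by at least
\[
\sum_{\{x,x'\}}\frac{\nu(x)\nu(x')}{\nu(x)+\nu(x')}\,(g(x)-g(x'))^2 .
\]
The average over $a$ is at least $\mathcal D/(4b)\ge\theta\cdot32b^2\mathcal D$.
\end{proof}

\section{Results}
\begin{theorem}[Vanishing noise]\label{thm:noisy}
There are absolute constants $d_0,C$ with the following property. Fix $\alpha\ge1$, let $n$ be sufficiently large, and suppose
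\[
d_0\le d\le\log^2n,\qquad\gamma\ge C\alpha\,d^7\,\frac{\log n}{n}.
\]
The output law $\hat p_\gamma$ of the pipeline satisfies $\EU\,\TV(\hat p_\gamma,p_\gamma)\le n^{-\alpha}$. One shot takes time
\begin{equation}\label{eq:time}
\exp\!\big(O\big(d\,(d+\alpha\log n)\log^4d\big)\big),
\end{equation}
which is polynomial in $n$ at every fixed depth.
\end{theorem}

\begin{theorem}[No noise]\label{thm:ideal}
For the same $\alpha,n,d$, there is a set of $O(d\,(d+\alpha\log n)\log^8d)$ qubits, independent of the gates, such that the marginal of $p$ on all other qubits can be sampled in time~\eqref{eq:time} with mean total variation error at most $n^{-\alpha}$. At fixed depth, this set has $O(\log n)$ qubits.
\end{theorem}

\subsection{Locality of Conditional Probabilities}
\begin{proposition}\label{prop:local}
There is an absolute constant $c_1>0$ such that the following hold with $\lambda=e^{-c_1d}$.
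\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Let $j\ge1$, and let $a,b\notin B$ be qubits whose cells are at distance at least $j$. Suppose $B\cup\{a,b\}$ is disjoint from $j$ cells lying in distinct columns. Then
\[
\EU\,\Ex_{x\sim p}\big|\Cov_p(x_a,x_b\mid x_B)\big|\le\lambda^j .
\]
\item Let $Q$ be a cell disjoint from $B$, and suppose $Q\cup B$ misses a whole column of cells. Then
\[
\EU\,\Ex_{x\sim p}\TV\big(p(x_Q\mid x_B),\unif\big)\le\frac{\lambda}{33m}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $f$ be the marginal on $B\cup\{a,b\}$, and call the $j$ unmeasured cells \emph{pins}. For strings $x,x'$ that agree outside $\{a,b\}$, define
\[
\langle g,g'\rangle=\tfrac12\,\Ex_{x_a,x_b,x_a',x_b'}\big[(x_a-x_a')(x_b-x_b')\,g(x)\,g'(x')\big],
\]
where the four bits are uniform. Then $\Delta=\langle f,f\rangle$ equals $(A_{\{a,b\}}f)^2\,\Cov_p(x_a,x_b\mid x_B)$. The covariance has absolute value at most one, so
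\begin{equation}\label{eq:root}
\Ex_{x\sim p}|\Cov|\le\Ex_{x\sim p}|\Cov|^{1/2}=\big\||\Delta|^{1/2}\big\|_1 .
\end{equation}
The square root has removed the denominator of the conditional probability. Moreover, $|\langle g,g'\rangle|\le2\,(A_{\{a,b\}}|g|)(A_{\{a,b\}}|g'|)$, so Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
\EU\big\||\langle g,g'\rangle|^{1/2}\big\|_1\le\big(2\,\EU\|g\|_1\,\EU\|g'\|_1\big)^{1/2}.
\end{equation}

Write $\Delta=\sum_T\Delta_T$, where $\Delta_T=\sum_{S\cup S'=T}\langle f_S,f_{S'}\rangle$. If $T$ contains a pin, then $\Delta_T=0$. Let $\mathcal K$ be the component of $T$ containing the cell of $a$, or the empty set if there is none. Suppose $\mathcal K$ does not contain the cell of $b$. By~\eqref{eq:factor}, the sum $\sum_{S\cup S'=T}f_S(x)f_{S'}(x')$ is the product of the corresponding sums for $\mathcal K$ and $T\setminus\mathcal K$. The first is symmetric in $x_a,x_a'$, and the second depends on neither. The factor $x_a-x_a'$ then makes $\Delta_T=0$.

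Now mark the pins and the cell of $a$. We claim that $\Delta_T\ne0$ implies $\phi_j(T)=1$. Each pin lies in a component $O$ of the complement of $\mathcal K$, to which we apply Lemma~\ref{lem:planar}. Suppose that for some pin $|\Gamma|\ge w$, or the rectangle of $\Gamma$ contains $O^c$ and hence both $a$ and $b$. Then $\Gamma$ is anchored and $|\Gamma|\ge j$. Otherwise every pin lies in the rectangle of its own $\Gamma$. That set is anchored and meets the pin's column, so the core meets $j$ different columns. The claim holds in both cases.

It follows that $\Delta=\sum_T\phi_j(T)\Delta_T$. Insert Lemma~\ref{lem:expand}. For each of its pairs $(N,V)$, splitting according to $N_1=N\cap S$ gives
\[
\sum_{T\supseteq N,\ T\cap V=\emptyset}\Delta_T
=\sum_{N_1\subseteq N}\big\langle f[N_1,\,V\cup(N\setminus N_1)],\ f[N\setminus N_1,\,V]\big\rangle .
\]
Lemma~\ref{lem:interface} applies to both arguments. Subadditivity of the square root, \eqref{eq:cs}, and Lemma~\ref{lem:expand} with $\xi=2\sqrt\eta$ yield
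\[
\EU\big\||\Delta|^{1/2}\big\|_1\le\sqrt2\sum_\iota(2\sqrt\eta)^{|N_\iota|}\le\sqrt2\,e^{j+1}(2\sqrt\eta)^{j/2}.
\]
This is at most $\lambda^j$ for $c_1=c_0/5$ and large $d$. Now use~\eqref{eq:root}.

(b) Let $f$ be the marginal on $Q\cup B$, and mark only $Q$. The quantity to bound is $\frac12\EU\|(1-A_Q)f\|_1$. Suppose $Q\in S$ and $f_S\ne0$, so that $S$ misses the unmeasured column. Apply Lemma~\ref{lem:planar} with $\mathcal K\ni Q$ and with $O$ containing that column. No rectangle with sides shorter than $w$ contains $O$. Hence $\Gamma$ is anchored and $\phi_1(S)=1$. Thus $(1-A_Q)f=(1-A_Q)\sum_S\phi_1(S)f_S$. Lemmas~\ref{lem:interface} and~\ref{lem:expand} bound the quantity by $\sum_\iota\eta^{|N_\iota|}\le e\sqrt\eta\le\lambda/(33m)$.
\end{proof}

For variables with values $\pm1$, regression on $x_b$ gives the identity
\[
\Ex\,\big|\Ex[x_a\mid x_B,x_b]-\Ex[x_a\mid x_B]\big|=\Ex\,\big|\Cov(x_a,x_b\mid x_B)\big| .
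\]
Suppose that $r$ cells in distinct columns are left unmeasured. Add the distant conditioning bits one at a time and use part (a). Ignoring the bits beyond cell distance $r$ then changes the conditional law of one bit by at most $n\lambda^r$ in mean total variation, where the history is drawn from $p$. Couple the exact and local sequential samplers until their first disagreement. For any sequence of bits outside those $r$ cells, this gives
\begin{equation}\label{eq:seq}
\EU\,\TV(\text{exact sampler},\ \text{local sampler})\le\zeta:=n^2\lambda^r\le n^{-\alpha-1}.
\end{equation}

For Theorem~\ref{thm:ideal}, omit $r$ consecutive cells of the first row and run Stage 2 on the rest. The omitted set has at most $rm$ qubits, and~\eqref{eq:seq} bounds the error. The run time is computed in Section~\ref{sec:time}.

\subsection{Fidelity Verification}\label{sec:fidelity}
We now prove the error bound of Theorem~\ref{thm:noisy}. The noise erases scattered bits, whereas~\eqref{eq:seq} needs whole cells. Lemma~\ref{lem:bit} connects the two.

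Fixed Pauli errors leave the gates independent 2-designs. By convexity of total variation, we may condition on those errors and treat readout noise alone. We also condition on the selected cells $Q_j$. Define
\[
\tilde p\big(y,(x_j)_j\big)=p(y)\prod_j\nu_j(x_j\mid y_j).
\]
If at least $r$ cells are selected, \eqref{eq:seq} shows that the law after Stage 3 is within mean distance $\zeta$ of $\tilde p$. It remains to compare $p$ and $\tilde p$ after the erasures.

\paragraph{From bits to cells.}
Choose $a_j$ uniformly among the erased bits of $Q_j$. By symmetry, the $a_j$ are independent and uniform in their cells. Let $\Del$ delete all of them. Stage 4 factors through $\Del$, so it suffices to bound the mean of $\TV(\Del\,p,\Del\,\tilde p)$.

Let $G_j=G_j(y_j)$ be the set that Lemma~\ref{lem:bit} assigns to $\nu_j(\cdot\mid y_j)$. Let $\Mrg_J$ merge $G_j$ for each $j\in J$, keeping $y$. If $J$ contains each selected band independently with probability $\theta$, then for every circuit
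\begin{equation}\label{eq:tensor}
\Ex_a\,D(\Del\,p\,\|\,\Del\,\tilde p)\le\Ex_J\,D(\Mrg_J\,p\,\|\,\Mrg_J\,\tilde p).
\end{equation}
To see this, replace the operations one cell at a time. For cell $j$, let $z$ consist of $y$ and the processed outputs of the other selected cells. Under $\tilde p$, the law of $x_j$ given $z$ is $\nu_j(\cdot\mid y_j)$. The chain rule splits the relative entropy into a term for $z$, which is unaffected, and a conditional term. Lemma~\ref{lem:bit} applies to the conditional term for each $z$.

\paragraph{Enough cells are merged.}
Since $\theta^{-1}=O(d^7)$, a large enough $C$ ensures $\gamma n\ge16k$. Each band then contains an erasure with probability at least $1/2$, independently. Averaged over the noise, $|J|$ is a sum of independent indicators with mean at least $\theta k/2\ge40\alpha\log n\ge4r$. The Chernoff bound gives
\begin{equation}\label{eq:chernoff}
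\Pr[\,|J|<2r\,]\le n^{-5\alpha}.
\end{equation}
In particular, fewer than $r$ cells are selected with probability at most $n^{-5\alpha}$.

\paragraph{Merging $2r$ cells.}
We use two estimates. First, if at least $r$ selected cells are summed out, the marginals of $p$ and $\tilde p$ are within mean total variation $\zeta+k\lambda^r\le2\zeta$. Indeed, they give $y$ the same law. The coupling behind~\eqref{eq:seq} applies to the remaining selected bits, and each uniform admixture costs at most $\lambda^r$.

Second, put $\tau_j=\TV(p(\cdot\mid y_j),\unif)$, which also bounds $\TV(\nu_j,\unif)$. Given $y_j$, the event $x_j\notin G_j$ has probability at most $33m\tau_j$ under either $p$ or $\tilde p$. Its probability averaged over the circuit and $y_j$ is at most $\lambda$, by Proposition~\ref{prop:local}(b). The radius-$r$ windows around the selected cells have disjoint cones, so they involve independent gates and, given the gates, independent outcomes. These events are therefore independent in the joint law of circuit and outcome, for both $p$ and $\tilde p$.

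Fix a set $J_0$ of $2r$ selected bands. A merged symbol carries the mass $\sum_{x_j\in G_j}=\sum_{x_j}-\sum_{x_j\notin G_j}$. Expanding and using the triangle inequality, with $|\cdot|_1$ the sum of absolute values,
\[
\big|\Mrg_{J_0}(p-\tilde p)\big|_1\le\sum_{J'\subseteq J_0}2^{|J'|}\,
\Big|\prod_{j\in J'}\one[x_j\notin G_j]\sum_{(x_j)_{j\in J_0\setminus J'}}(p-\tilde p)\Big|_1 .
\]
If $|J'|\ge r$, the second estimate bounds the mean of the norm by $2\lambda^r$. Otherwise at least $r$ cells are summed out, and the first bounds it by $4\zeta$. Since $\sum_{J'}2^{|J'|}=9^r$,
\begin{equation}\label{eq:merge}
\EU\,\TV(\Mrg_{J_0}p,\Mrg_{J_0}\tilde p)\le2\cdot9^r\zeta\le2n^2\lambda^{r/2}\le2n^{-2\alpha-3}.
\end{equation}

\paragraph{Total error.}
The uniform admixture gives $p/\tilde p\le(2^m\lambda^{-r})^k\le e^{n-1}$, and merging preserves this bound. For $0\le t\le e^{n-1}$ we have $t\log t-t+1\le(n-1)(t-1)_++(1-t)_+$. Hence $D\le n\,\TV$ for every merged pair. When $|J|\ge2r$, data processing lets us replace $J$ by its first $2r$ elements. Equations~\eqref{eq:tensor}--\eqref{eq:merge} now give
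\[
\EU\,\Ex\,D(\Del\,p\,\|\,\Del\,\tilde p)\le n\big(2n^{-2\alpha-3}+n^{-5\alpha}\big)\le3n^{-2\alpha-2}.
\]
By Pinsker's and Jensen's inequalities, the mean total variation is at most $2n^{-\alpha-1}$. Adding the error of Stage 2,
\[
\EU\,\TV(\hat p_\gamma,p_\gamma)\le2n^{-\alpha-1}+\zeta+n^{-5\alpha}\le n^{-\alpha}.
\]

\subsection{Performance and Scalability}\label{sec:time}
Stages 2 and 3 draw one bit at a time. Each draw needs two marginal probabilities on a square of side $O(rKd)$. Removing the gates outside its cone leaves a planar tensor network of side $O(rKd)$ and bond dimension $2^{O(d)}$. Contracting it site by site keeps $O(rKd)$ bonds open and costs $\exp(O(rKd^2))$, as in~\cite{markov,napp}. Since $rd=O(d+\alpha\log n)$, the $n$ draws take time~\eqref{eq:time}. This completes the proofs of Theorems~\ref{thm:noisy} and~\ref{thm:ideal}.\hfill$\square$

\medskip
Shots are independent and need only the gate list, so $M$ shots can be divided among any number of jobs without communication. Their joint law with the circuit is within $Mn^{-\alpha}$ of that of $M$ shots from the noisy device. For polynomial $M$ and large enough $\alpha$, every statistic of the data thus has almost the same distribution in the two cases. This includes the empirical XEB score.

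\section{Discussion}
At fixed depth, Theorem~\ref{thm:noisy} lowers the noise rate known to permit efficient sampling from a constant to order $(\log n)/n$. This is the scale that appears in the conditional hardness result of~\cite{gohard}. For depths above a sufficiently large multiple of $\log n$ and noise in every layer, the sampler of~\cite{go} is stronger than ours. Our contribution is the range below that depth, where anticoncentration can fail.

The result has three limits. First, $d_0$ and the polynomial exponent are very large, and we have not optimized them. The theorems do not apply to 53 qubits and 20 cycles, and they do not improve the measured times of~\cite{wold,zhao}. Second, we use 2-design gates, whereas the Sycamore hardware used fixed fSim gates and a discrete set of single-qubit gates. Third, we do not prove the Scrooge hypothesis itself. The conditional theorem of~\cite{liu} is stated for all constant depths above the critical one, and we do not reach that depth.

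\section{Conclusion}
Two-dimensional random circuits of sufficiently large constant depth can be sampled classically in polynomial time once they suffer logarithmically many readout errors per shot. Without noise, all but logarithmically many of their output bits can be sampled. Natural next steps are to reduce $d_0$, to treat fixed entangling gates, and to obtain polynomial time between constant and logarithmic depth.

\section*{Reproducibility}
No experiments or numerical computations were performed. Apart from textbook inequalities and twirling identities, the only result used without proof is Rothaus's lemma, stated in the proof of Lemma~\ref{lem:bit}.

\end{document}
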